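\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imag}{Im}

\title{For most frequencies, the sharp growth exponent of the resolvent under strong trapping is $n-1$}
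\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stable trapped rays can make the outgoing solution operator of the Helmholtz equation in $\R^n$ exponentially large along a sequence of frequencies. Lafontaine, Spence, and Wunsch showed that its norm is nevertheless $O(k^{5n/2+\eps})$ once a set of frequencies $k$ of arbitrarily small measure is removed. Chandler-Wilde and Sadeghi lowered the exponent to $2n+\eps$.

We find the optimal bound. For a nondecreasing function $\Phi$, the norm is $O(\Phi(k))$ outside a set of finite measure, for every obstacle, \emph{if and only if} $\int^\infty k^{n-2}\Phi(k)^{-1}\rd k<\infty$. Thus the bound $k^{n-1}(\log k)^{1+\eps}$ always holds, and the bound $k^{n-1}\log k$ can fail.

The upper bound holds for all compact Dirichlet obstacles, with a constant independent of the obstacle, and extends to black-box scattering. Its optimality is shown, in every dimension $n\geq2$, by a single $C^\infty$ obstacle with an ellipsoidal cavity.

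\medskip\noindent
\textbf{Keywords.} Helmholtz equation, high frequency, trapping, resolvent, weak-type estimate, quasimode, ellipsoid.
\end{abstract}

\section{Introduction}

\subsection{Motivation: the size of the solution operator at most frequencies}\label{sec:motivation}

At high frequency, the size of the solution operator of a scattering problem is governed by the rays that the scatterer traps. This paper determines how large that operator can be when a small set of frequencies is disregarded. The upper bounds are valid in the black-box framework of Sj\"ostrand--Zworski \cite{SZ}, summarised in \S\ref{sec:bb}, but we describe them first for the exterior Dirichlet problem.

Let $\cO\subset\R^n$, $n\geq 2$, be a compact set whose complement $\cO_+$ is connected. We call such a set an \emph{obstacle}; no regularity is assumed. For $k>0$ and compactly supported $f\in L^2(\cO_+)$, let $u=R(k)f$ be the solution of
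\[
\Delta u+k^2u=-f\ \text{ in }\cO_+,\qquad u=0\ \text{ on }\partial\cO_+,\qquad
\partial_ru-\ri ku=o\big(r^{-(n-1)/2}\big)\ \text{ as }r=|x|\to\infty .
\]
Equivalently, $R(k)$ is the limit from $\Imag k>0$ of $(P-k^2)^{-1}$, where $P=-\Delta$ has form domain $H_0^1(\cO_+)$. We study the $L^2(\cO_+)\to L^2(\cO_+)$ norm $\|\chi R(k)\chi\|$, where $\chi\in C_c^\infty(\R^n)$ is real valued.

For smooth nontrapping obstacles this norm is $O(k^{-1})$; see \cite[\S4.6]{DZ} and the references in \cite[\S1.1]{LSW}. For general smooth obstacles it is $O(\re^{\alpha k})$ for some $\alpha>0$, by a theorem of Burq \cite{Burq}. Exponential growth along a sequence does occur when the obstacle has a cavity shaped like an ellipse \cite[\S2.5]{BCGLL}, and for rough obstacles the growth along a sequence can be arbitrarily fast \cite{CS25}.

Lafontaine, Spence, and Wunsch discovered that such frequencies are rare. They proved \cite[Theorem 1.1]{LSW} that, for a Lipschitz obstacle and any $k_0,\delta,\eps>0$, there is a set $J$ with Lebesgue measure $|J|\le\delta$ such that
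\begin{equation}\label{eq:old}
\|\chi R(k)\chi\|\leq Ck^{s+\eps}\qquad\text{for all }k\in[k_0,\infty)\setminus J,
\end{equation}
with $s=5n/2$. For $C^{1,\sigma}$ boundaries they obtained $s=5n/2-1$, and they left the sharp exponent open \cite[\S1.2]{LSW}. The best earlier result known to us is due to Chandler-Wilde and Sadeghi: \eqref{eq:old} holds with $s=2n$ for every obstacle. (This is stated in \cite[(2.16)]{CS26}, which refers to a companion paper for the proof.)

We ask: \emph{exactly which functions of $k$ can stand on the right-hand side of \eqref{eq:old}?}

\subsection{Statement of main results (for Dirichlet obstacles)}

The answer comes from two-sided bounds on the distribution function
\begin{equation}\label{eq:m}
m_\chi(K,t):=\big|\{k\in[K,2K]:\ \|\chi R(k)\chi\|>t\}\big| .
\end{equation}
Throughout, $k_0>0$ is fixed and $\Phi:[k_0,\infty)\to(0,\infty)$ is nondecreasing.

\begin{theorem}[Resolvent estimate for most frequencies]\label{thm:upper}
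Let $\cO\subset\R^n$, $n\geq2$, be an obstacle.

(i) For every $\chi$ there exists $C=C(n,k_0,\chi)$ such that
\begin{equation}\label{eq:weak}
m_\chi(K,t)\leq C\,\frac{K^{n-1}}{t}\qquad\text{for all }K\geq k_0\text{ and }t>0 .
\end{equation}

(ii) Suppose that
\begin{equation}\label{eq:test}
\int_{k_0}^\infty\frac{k^{n-2}}{\Phi(k)}\,\rd k<\infty .
\end{equation}
For every $\delta>0$ there is a set $J\subset[k_0,\infty)$ with $|J|\leq\delta$ such that, for every $\chi$,
\begin{equation}\label{eq:main}
\|\chi R(k)\chi\|\leq \frac{C}{\delta}\,\Phi(k)\qquad\text{for all }k\in[k_0,\infty)\setminus J,
\end{equation}
where $C=C(n,k_0,\Phi,\chi)$. In particular, one can take $\Phi(k)=k^{n-1}\log^{1+\eps}(2+k)$ for any $\eps>0$.
\end{theorem}

The obstacles showing that this cannot be improved are the $n$-dimensional versions of the standard example of elliptic trapping.

\begin{definition}[Ellipsoidal cavity]
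Let $\cA:=\{a\in\R^n:0<a_1<\dots<a_n\}$. For $a\in\cA$ let
\[
E_a:=\Big\{x\in\R^n:\sum_{i=1}^n\frac{x_i^2}{a_i}<1\Big\},\qquad L_a:=[-\sqrt{a_1},\sqrt{a_1}]\times\{0\}^{n-1},
\]
so that $L_a$ is the shortest axis of the ellipsoid $E_a$. An obstacle \emph{has an $E_a$-cavity} if $\cO_+\cap V=E_a\cap V$ for some open neighbourhood $V$ of $L_a$.
\end{definition}

There are $C^\infty$ obstacles of this kind for every $a$. For instance, take the shell $\overline{2E_a}\setminus E_a$, drill a channel through it along the positive $x_n$-axis, and round off the edges.

\begin{theorem}[Optimality of Theorem \ref{thm:upper}]\label{thm:lower}
Let $n\geq2$. For almost every $a\in\cA$, the following holds for every obstacle with an $E_a$-cavity and every $\chi$ equal to one near $L_a$.

(i) There exist $c>0$ and $K_0>1$ such that
\begin{equation}\label{eq:lower}
m_\chi(K,t)\geq c\,\min\Big\{\frac{K^{n-1}}{t},\ \frac{K}{(\log K)^2}\Big\}\qquad\text{for all }K\geq K_0\text{ and }0<t\leq\re^{cK}.
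\end{equation}
For an unbounded set of $K$, the same bound holds without the factor $(\log K)^2$.

(ii) If $\Phi$ is any nondecreasing function for which \eqref{eq:test} fails, then for every $C>0$ the set $\{k\geq k_0:\|\chi R(k)\chi\|>C\Phi(k)\}$ has infinite measure.
\end{theorem}

The sharp exponent in \eqref{eq:old} is therefore $s=n-1$, whether one considers all obstacles or only smooth ones. Several comments are in order.

\begin{enumerate}
\item In two and three dimensions the exponent drops from $4$ and $6$ to $1$ and $2$. The constant in \eqref{eq:main} does not depend on the obstacle, although $J$ does. For a \emph{closed} cavity, the exponent $n-1$ follows from Weyl's law, as noted in \cite[\S2.1]{CS26}. Theorem \ref{thm:upper} says that an open cavity obeys the same bound.

\item The black-box version of Theorem \ref{thm:upper} is Theorem \ref{thm:bb}. It replaces the exponent $5n^\#/2$ of \cite[Theorem 3.3]{LSW} by the optimal $n^\#-1$, and covers Neumann obstacles, penetrable obstacles, and variable coefficients. For a penetrable ball we obtain the exponent $1$ in every dimension (Corollary \ref{cor:ball}).

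\item If one excludes sets of density zero instead of sets of finite measure, the threshold is $k^{n-2}$. Indeed, by \eqref{eq:weak}, the set where $\|\chi R(k)\chi\|>\omega(k)k^{n-2}$ has density zero whenever $\omega(k)\to\infty$. By the last statement in Theorem \ref{thm:lower}(i), this set can have positive upper density for every constant $\omega$. A lower bound $k^{n-2}$ at all frequencies was derived in \cite[Lemma 3.9]{LSW} from an unproved equidistribution hypothesis on quasimodes.

\item The proof in \cite{LSW} counts resonances and then applies the semiclassical maximum principle of Tang--Zworski \cite{TZ}. Our proof of Theorem \ref{thm:upper} stays in the upper half-plane, and so does not describe $J$ in terms of resonances. It combines a Weyl-type bound on the localised spectral projector with a weak-$L^1$ inequality for resolvents placed between Hilbert--Schmidt operators. That inequality is due to Naboko \cite{Naboko}, and is a basic tool in the work of Aizenman, Elgart, Naboko, Schenker, and Stolz \cite{AENSS} on Anderson localisation.

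\item The quasimodes used for Theorem \ref{thm:lower} are cut-off bouncing-ball eigenfunctions of $E_a$, as in \cite{BCGLL} for $n=2$. The difficulty is to find $cK^n$ of them whose frequencies lie in $[K,2K]$ and do not cluster. We do this by counting close pairs on average over $a$. Averaging over a family is an established way to control level spacings; see Sarnak \cite{Sarnak} for flat tori and Gomes--Hassell \cite{GH} for KAM quasimodes. For Bohr--Sommerfeld rules on the ellipse see \cite{HZ}, and for generic simplicity of its spectrum see \cite{HJ}.

\item Our argument does not identify the exceptional null set of parameters $a$. Nor does it remove the logarithm in \eqref{eq:lower} for all large $K$. That logarithm matters only when $t<K^{n-2}(\log K)^2$, and has no effect on Part (ii).
\end{enumerate}

\subsection{Applications to numerical analysis}

For the $hp$-finite- and boundary-element methods discussed in \cite[\S1.3]{LSW}, any polynomial bound on the resolvent suffices. We give two consequences of Theorem \ref{thm:upper} in which the exponent itself matters.

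\subsubsection{Stability at a randomly chosen frequency}

\begin{corollary}[Fractional moments of the resolvent]
Let $C$ be as in \eqref{eq:weak}. For every obstacle, $K\geq k_0$, and $0<p<1$,
\[
\frac1K\int_K^{2K}\|\chi R(k)\chi\|^p\,\rd k\leq\frac{(CK^{n-2})^p}{1-p}.
\]
\end{corollary}

\begin{proof}
By \eqref{eq:weak}, the left-hand side is at most $p\int_0^\infty t^{p-1}\min\{1,CK^{n-2}/t\}\,\rd t$.
\end{proof}

In two dimensions these moments are thus bounded uniformly in both $K$ and the obstacle.

\subsubsection{Conditioning of first-kind integral equations}

Let $\Gamma$ be compact with $\partial\cO\subset\Gamma\subset\cO$. Let $A_k:H^{-1}_\Gamma\to(H^{-1}_\Gamma)^*$ be the first-kind integral operator of \cite{CS26}, with the $k$-weighted norms used there. When $\Gamma$ is a Lipschitz boundary, it corresponds to the single-layer equation. Let $\Sigma$ be the Dirichlet spectrum of the bounded open set $\cO\setminus\Gamma$, and let $\chi=1$ on an open ball about the origin containing $\cO$. By \cite[Theorem 2.3]{CS26},
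\begin{equation}\label{eq:CS}
\|A_k^{-1}\|\leq Ck^2\big(\|\chi R(k)\chi\|+\dist(k^2,\Sigma)^{-1}\big)\qquad\text{for }k\geq k_0,\ k^2\notin\Sigma,
\end{equation}
the last term being absent if $\Gamma=\cO$. By Remark \ref{rem:interior}, that term also satisfies \eqref{eq:main}. We obtain the following improvement of the bound $k^{2n+2+\eps}$ in \cite[Corollary 2.8]{CS26}.

\begin{corollary}[Bound on $A_k^{-1}$ for most frequencies]
For all $\delta,\eps>0$ there are $C>0$ and a set $J$ with $|J|\leq\delta$ such that $\|A_k^{-1}\|\leq Ck^{n+1}\log^{1+\eps}(2+k)$ for all $k\in[k_0,\infty)\setminus J$.
\end{corollary}

\section{Summary of the black-box framework}\label{sec:bb}

\subsection{Abstract setting}\label{sec:abstract}

We follow \cite{SZ} and \cite[Chapter 4]{DZ}. Write $B_R:=\{|x|<R\}$. Let $P$ be a self-adjoint operator, with domain $\cD$, on a Hilbert space
\[
\cH=\cH_{R_0}\oplus L^2(\R^n\setminus B_{R_0}).
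\]
We assume that:
\begin{itemize}
\item if $u\in\cD$, then $u|_{\R^n\setminus B_{R_0}}\in H^2$ and $(Pu)|_{\R^n\setminus B_{R_0}}=-\Delta(u|_{\R^n\setminus B_{R_0}})$;
\item every $v\in H^2(\R^n)$ that vanishes near $\overline{B_{R_0}}$ lies in $\cD$ (by symmetry of $P$, we then have $Pv=-\Delta v$);
\item $\mathbf 1_{B_{R_0}}(P+\ri)^{-1}$ is compact, where $\mathbf 1_{B_{R_0}}$ is the projection onto $\cH_{R_0}$.
\end{itemize}
In this setting a \emph{cut-off} is a real $\chi\in C_c^\infty(\R^n)$ that is constant near $\overline{B_{R_0}}$. It acts on $\cH_{R_0}$ as multiplication by that constant. The operator $\chi R(k)\chi:=\chi(P-k^2)^{-1}\chi$ continues meromorphically from $\Imag k>0$ across $(0,\infty)$ \cite[Theorem 4.4]{DZ}. We set its norm equal to $+\infty$ at the real poles, which form a discrete set, and define $m_\chi$ by \eqref{eq:m}.

Fix $R_1>R_0$ and a real $\psi\in C_c^\infty(B_{R_1})$ equal to one near $\overline{B_{R_0}}$. Regard $B_{R_1}$ as a subset of a large flat torus $\mathbb T$. The \emph{reference operator} on $\cH_{R_0}\oplus L^2(\mathbb T\setminus B_{R_0})$ is
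\[
P^\#u:=P(\psi u)-\Delta\big((1-\psi)u\big),\qquad\text{defined when }\psi u\in\cD\text{ and }(1-\psi)u\in H^2(\mathbb T).
\]
It is self-adjoint with discrete spectrum, and it agrees with $P$ on elements supported in $B_{R_1}$; see \cite[\S4.3]{DZ}. Our last assumption is that, for some $n^\#\geq n$, its eigenvalues $\lambda_j$, repeated according to multiplicity, satisfy
\begin{equation}\label{eq:growth}
\#\{j:|\lambda_j|\leq\Lambda\}\leq C\Lambda^{n^\#/2}\qquad\text{for }\Lambda\geq1 .
\end{equation}
For operators bounded below, this is the growth condition of \cite[\S2.1]{LSW}.

\subsection{Scattering problems covered by the framework}\label{sec:examples}

The Dirichlet Laplacian outside any obstacle $\cO\subset B_{R_0}$ is covered, with $n^\#=n$. Extension by zero embeds its form domain in $H^1(\R^n)$, which gives the compactness assumption. The same embedding on the torus gives \eqref{eq:growth} by the min-max principle. There are no poles in $(0,\infty)$, by Rellich's theorem and unique continuation.

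Penetrable obstacles are described by
\begin{equation}\label{eq:penetrable}
P=-\varrho^{-1}\nabla\cdot(\alpha\nabla\,\cdot\,)\quad\text{on }L^2(\R^n,\varrho\,\rd x),\quad\text{with form domain }H^1(\R^n).
\end{equation}
Here $\alpha$ and $\varrho$ are measurable, bounded above and below by positive constants, and equal to one outside a compact subset of $B_{R_0}$. Again the min-max principle gives $n^\#=n$. For Lipschitz Neumann obstacles and further examples, see \cite[\S2.2]{LSW} and \cite[\S4.1]{DZ}.

\section{Upper bounds for most frequencies (including the proof of Theorem \ref{thm:upper})}

We first state the two ingredients. The first is the weak-$L^1$ inequality of \cite{Naboko}; see also \cite[Lemma 3.1]{AENSS}. We include a short proof, based on the determinant argument familiar from trace-class scattering theory \cite[\S6.1]{Yafaev}. The Hilbert--Schmidt and trace norms are written $\|\cdot\|_\HS$ and $\|\cdot\|_1$.

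\begin{theorem}[Weak-$L^1$ inequality \cite{Naboko,AENSS}]\label{thm:naboko}
Let $P$ be self-adjoint, let $T$ be Hilbert--Schmidt, and let $M(z):=T^*(P-z)^{-1}T$. Then, for all $\eps,t>0$,
\[
\big|\{\lambda\in\R:\|M(\lambda+\ri\eps)\|>t\}\big|\leq\frac{2\pi}{\log2}\,\frac{\|T\|_\HS^2}{t}.
\]
\end{theorem}

\begin{proof}
Let $B(z):=-\ri t^{-1}M(z+\ri\eps)$. This is a holomorphic trace-class family in $\Imag z>-\eps$, and $B+B^*=2t^{-1}\Imag M\geq0$. Hence
\[
|\det(I+B)|^2=\det(I+B+B^*+B^*B)\geq1+\|B\|^2 .
\]
The function $v:=\log|\det(I+B)|$ is therefore harmonic in $\Imag z>-\eps$, and
\[
\tfrac12\log\big(1+\|B(z)\|^2\big)\leq v(z)\leq\|B(z)\|_1\leq\frac{\|T\|_\HS^2}{t(\Imag z+\eps)} .
\]
In particular $v$ is bounded in $\Imag z\geq0$, so it is the Poisson integral of its values on $\R$. For $y>0$ this gives
\[
\int_\R\frac{y^2}{\lambda^2+y^2}\,v(\lambda)\,\rd\lambda=\pi y\,v(\ri y)\leq\frac{\pi\|T\|_\HS^2}{t}.
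\]
Letting $y\to\infty$, we obtain $\int_\R v\leq\pi\|T\|^2_\HS/t$. Finally, $v\geq0$, and $v(\lambda)\geq\frac12\log2$ wherever $\|M(\lambda+\ri\eps)\|>t$.
\end{proof}

The second ingredient concerns the spectral projector $\Pi_\Lambda:=\mathbf 1_{[-\Lambda,\Lambda]}(P)$. It is proved in Appendix \ref{app:weyl}.

\begin{lemma}[Weyl-type bound on the localised spectral projector]\label{lem:weyl}
(i) If $P$ is the Dirichlet Laplacian on an arbitrary open subset of $\R^n$, then $\|\chi\Pi_\Lambda\|_\HS^2\leq\re\,(\Lambda/4\pi)^{n/2}\|\chi\|_{L^2}^2$ for all $\Lambda>0$.

(ii) If $P$ is as in \S\ref{sec:abstract} and $\chi$ is a cut-off, then $\|\chi\Pi_\Lambda\|_\HS^2\leq C\Lambda^{n^\#/2}$ for all $\Lambda\geq1$.
\end{lemma}

\begin{proposition}[Bound on the distribution function]\label{prop:abstract}
Let $P$ be self-adjoint and let $\chi$ be bounded and self-adjoint. Suppose that $\chi R(k)\chi:=\lim_{\eps\downarrow0}\chi(P-k^2-\ri\eps)^{-1}\chi$ exists in norm for almost every $k>0$. Then
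\[
m_\chi(K,t)\leq\frac{10\,\|\chi\Pi_{5K^2}\|_\HS^2+2\|\chi\|^2}{Kt}\qquad\text{for all }K,t>0 .
\]
\end{proposition}

\begin{proof}
If $t<2\|\chi\|^2/K^2$, the claim follows from $m_\chi(K,t)\leq K$. Suppose then that $t\geq2\|\chi\|^2/K^2$. Let $T:=\Pi_{5K^2}\chi$, which we may assume is Hilbert--Schmidt, and let $M$ be as in Theorem \ref{thm:naboko}. For $\lambda\in[K^2,4K^2]$ and $\eps>0$, the spectral theorem gives
\[
\big\|\chi(P-\lambda-\ri\eps)^{-1}\chi-M(\lambda+\ri\eps)\big\|
=\big\|\chi(P-\lambda-\ri\eps)^{-1}(I-\Pi_{5K^2})\chi\big\|\leq\frac{\|\chi\|^2}{K^2}\leq\frac t2 .
\]
By Theorem \ref{thm:naboko}, applied with $t/2$,
\[
\big|\{\lambda\in[K^2,4K^2]:\|\chi(P-\lambda-\ri\eps)^{-1}\chi\|>t\}\big|\leq\frac{4\pi}{\log2}\frac{\|T\|_\HS^2}{t}\leq\frac{20\|T\|_\HS^2}{t}.
\]
Fatou's lemma, applied to the indicator functions of these sets, gives the same bound in the limit $\eps\downarrow0$. It remains to substitute $\lambda=k^2$, noting that $\rd k\leq\rd\lambda/(2K)$.
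\end{proof}

\begin{theorem}[Black-box version of Theorem \ref{thm:upper}]\label{thm:bb}
Let $P$ be as in \S\ref{sec:abstract}.

(i) For every cut-off $\chi$ there exists $C$ such that $m_\chi(K,t)\leq CK^{n^\#-1}/t$ for all $K\geq k_0$ and $t>0$.

(ii) Suppose that $\int_{k_0}^\infty k^{n^\#-2}\Phi(k)^{-1}\rd k<\infty$. For every $\delta>0$ there is a set $J$ with $|J|\leq\delta$ such that \eqref{eq:main} holds for every cut-off $\chi$, with $C=C(P,k_0,\Phi,\chi)$.
\end{theorem}

\begin{proof}
Part (i) follows from Proposition \ref{prop:abstract} and Lemma \ref{lem:weyl}(ii).

For Part (ii), let $K_j:=2^jk_0$. Since $\Phi$ is nondecreasing, for $j\geq1$ we have
\[
\frac{K_j^{n^\#-1}}{\Phi(K_j)}\leq 2^{n^\#-1}\int_{K_{j-1}}^{K_j}\frac{k^{n^\#-2}}{\Phi(k)}\,\rd k,
\qquad\text{and hence}\qquad S:=\sum_{j\geq0}\frac{K_j^{n^\#-1}}{\Phi(K_j)}<\infty .
\]
For $l\geq1$ fix a cut-off $\chi_l$ equal to one on $B_l$, and let $C_l$ be its constant in Part (i). Put $N_l:=2^lC_lS/\delta$ and
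\[
J_l:=\{k\geq k_0:\|\chi_lR(k)\chi_l\|>N_l\Phi(k)\},\qquad J:=\bigcup_{l\geq1}J_l .
\]
Then
\[
|J_l|\leq\sum_{j\ge0}m_{\chi_l}\big(K_j,N_l\Phi(K_j)\big)\leq \frac{C_lS}{N_l}=2^{-l}\delta,
\]
so $|J|\leq\delta$. Given $\chi$, choose $l$ with $\supp\chi\subset B_l$. Then $\chi=\chi\chi_l$, and so $\|\chi R(k)\chi\|\leq\|\chi\|_{L^\infty}^2N_l\Phi(k)$ for $k\notin J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Proposition \ref{prop:abstract} and Lemma \ref{lem:weyl}(i) give \eqref{eq:weak} for every real $\chi\in C_c^\infty(\R^n)$, with a constant depending only on $n$, $k_0$, $\|\chi\|_{L^2}$, and $\|\chi\|_{L^\infty}$. Part (ii) follows as in the previous proof, with $n^\#=n$ and with the functions $\chi_l$ chosen independently of $\cO$.
\end{proof}

\begin{remark}[Bounded domains]\label{rem:interior}
The same proof applies to the Dirichlet Laplacian on a bounded open set, with $\chi=1$ on that set. The norm being estimated is then the reciprocal of the distance from $k^2$ to the spectrum, as in \eqref{eq:CS}.
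\end{remark}

Symmetry lowers the exponent, because it creates multiplicities (compare \cite[Remark 3.4]{LSW}).

\begin{corollary}[Improved estimate for a penetrable ball]\label{cor:ball}
Let $P$ be given by \eqref{eq:penetrable} with $\alpha$ and $\varrho$ radial. Then, for every $n\geq2$, the conclusions of Theorem \ref{thm:bb} hold with $2$ in place of $n^\#$. In particular, \eqref{eq:main} holds with $\Phi(k)=k\log^{1+\eps}(2+k)$.
\end{corollary}

\begin{proof}
It suffices to prove Part (i) of Theorem \ref{thm:bb} for radial $\chi$. Choose one nonzero spherical harmonic $Y_\ell$ of each degree $\ell\geq0$, and let $\cH_0$ be the closed span of the functions $f(|x|)Y_\ell(x/|x|)$. This subspace reduces $P$ and $\chi$. Their action on the radial factor depends only on $\ell$, so restriction to $\cH_0$ does not change $\|\chi R(k)\chi\|$. By Proposition \ref{prop:abstract} on $\cH_0$, we need only show that $\|\chi\Pi_\Lambda|_{\cH_0}\|_\HS^2\leq C\Lambda$ for $\Lambda\geq1$.

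Repeat the proof of Lemma \ref{lem:weyl}(ii) on $\cH_0$, with $\chi'=\chi$. In place of $P^\#$ use the Dirichlet realisation of \eqref{eq:penetrable} on a ball $B_R\supset\supp\chi\cup\overline{B_{R_0}}$, restricted in the same way. By min-max comparison with the Laplacian, the number of its eigenvalues up to $\Lambda$ is at most the number of pairs $(\ell,i)$ with $j_{\ell+n/2-1,i}\leq C\Lambda^{1/2}$. Here $j_{\nu,i}$ is the $i$th positive zero of the Bessel function $J_\nu$. Since $j_{\nu,i}\geq c(\nu+i)$, this number is $O(\Lambda)$, which is \eqref{eq:growth} with $n^\#=2$.
\end{proof}

For the three-dimensional ball, \cite[Corollary 3.8]{LSW} gives the exponent $6+1/6$. The exponent $1$ is the one suggested by the explicit bounds on the scattered field in \cite{Cap,CLP}; see \cite[Remark 3.10]{LSW}.

\section{Lower bounds for ellipsoidal cavities (including the proof of Theorem \ref{thm:lower})}

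Write $x=(x_1,x')$. For $\rho,c>0$, we call $\mu>0$ a \emph{$(\rho,c)$-frequency} of $E_a$ if there exists $u\in H_0^1(E_a)$ with
\begin{equation}\label{eq:localised}
-\Delta u=\mu^2u,\qquad\|u\|_{L^2(E_a)}=1,\qquad\|u\|_{L^2(E_a\cap\{|x'|>\rho\})}\leq\re^{-c\mu}.
\end{equation}
Most of this section is devoted to the following result.

\begin{proposition}[Many well-separated bouncing-ball frequencies]\label{prop:separated}
For almost every $a\in\cA$ and every $\rho>0$, there exist $c>0$ and $K_0>1$ with the following property. For all $K\geq K_0$, the interval $[K,2K]$ contains at least $cK^n$ $(\rho,c)$-frequencies of $E_a$ whose mutual distances are at least $cK^{1-n}(\log K)^{-2}$. For an unbounded set of $K$, the same holds with mutual distances at least $cK^{1-n}$.
\end{proposition}

\subsection{Separation of variables}

The separated eigenfunctions depend on parameters $p=(\kappa,b,a)$, where $\kappa>0$, $a\in\cA$, and $b=(b_2,\dots,b_n)$ satisfies $0<b_j<a_j-a_{j-1}$. Let
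\[
A(s):=\prod_{i=1}^n(a_i-s),\qquad Q(s):=\kappa^2\prod_{i=2}^n(a_i-b_i-s),
\]
and define the actions $I(p)=(I_1,\dots,I_n)$ by
\begin{equation}\label{eq:actions}
I_1:=\frac12\int_0^{a_1}\sqrt{\frac{Q(s)}{A(s)}}\,\rd s,\qquad
I_j:=\frac12\int_{a_j-b_j}^{a_j}\sqrt{\frac{Q(s)}{A(s)}}\,\rd s\quad(2\le j\le n).
\end{equation}

\begin{lemma}[Quantisation condition]\label{lem:quant}
Given $a^0\in\cA$ and $\rho>0$, there exists $\beta>0$ such that the following holds. Let $b^0\in(0,\beta)^{n-1}$, and let $U$ be a sufficiently small closed ball centred at $(1,b^0,a^0)$. Then there are $c,C,h_0>0$ and smooth maps $\Theta_h:U\to\R^n$, $0<h<h_0$, such that
\[
\|\Theta_h-I\|_{C^1(U)}\leq Ch,
\]
and $\kappa/h$ is a $(\rho,c)$-frequency of $E_a$ whenever $\Theta_h(\kappa,b,a)\in\pi h\Z^n$.
\end{lemma}

\begin{proof}
\emph{Step 1: coordinates.} Put $a_0:=0$ and $E_a^+:=E_a\cap(0,\infty)^n$. Jacobi's ellipsoidal coordinates $s_j\in(a_{j-1},a_j)$ of $x\in E_a^+$ are defined by
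\begin{equation}\label{eq:jacobi}
1-\sum_{i=1}^n\frac{x_i^2}{a_i-s}=\frac{\prod_j(s_j-s)}{A(s)},\qquad\text{that is,}\qquad
x_i^2=\frac{\prod_j(a_i-s_j)}{\prod_{l\neq i}(a_i-a_l)}.
\end{equation}
They give a diffeomorphism from $\prod_j(a_{j-1},a_j)$ onto $E_a^+$, which extends to a homeomorphism of the closures. We have $\partial x_i/\partial s_j=-x_i/(2(a_i-s_j))$. Using the first identity in \eqref{eq:jacobi} and its $s$-derivative at the points $s_j$, we find that the Euclidean metric is
\[
\sum_j\frac{D_j}{4|A(s_j)|}\,\rd s_j^2,\qquad D_j:=(-1)^{j-1}\prod_{l\neq j}(s_l-s_j)>0 .
\]
Introduce $y_j\in[0,1]$ by
\[
y_j:=\frac1{T_j}\int_{a_{j-1}}^{s_j}\frac{\rd s}{2\sqrt{|A(s)|}},\qquad T_j:=\int_{a_{j-1}}^{a_j}\frac{\rd s}{2\sqrt{|A(s)|}},
\]
and write $s_j=\sigma_j(y_j,a)$. Substitute $s=a_{j-1}\cos^2\phi+a_j\sin^2\phi$ with $\phi\in[0,\pi/2]$ if $j\geq2$, and $s=a_1(1-\phi^2)$ with $\phi\in[-1,0]$ if $j=1$. The integrand then becomes smooth and positive up to the endpoints. Hence $T_j$ is smooth on $\cA$, $\sigma_j$ is smooth on $[0,1]\times\cA$, and $\partial_y\sigma_j>0$ for $0<y<1$.

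The metric is now $\sum_jT_j^2D_j\,\rd y_j^2$. Let $W:=\prod_{i<j}(s_j-s_i)$. Since $W/D_j$ does not depend on $y_j$,
\begin{equation}\label{eq:laplacian}
\rd x=T_1\cdots T_n\,W\,\rd y,\qquad\Delta=\sum_j\frac1{T_j^2D_j}\,\partial_{y_j}^2 .
\end{equation}
By \eqref{eq:jacobi}, $x_j^2\leq C(a_j-s_j)$ uniformly for $a$ near $a^0$. We can therefore fix $\beta>0$ so small that, for $a$ near $a^0$, we have $3\beta<a_j-a_{j-1}$ for all $j\geq2$, and
\begin{equation}\label{eq:G}
|x'|\leq\rho\quad\text{on}\quad G:=\{s_j\geq a_j-2\beta\text{ for all }j\geq2\}.
\end{equation}
Note that $W\geq\beta^{n(n-1)/2}$ on $G$. Take $U$ so small that these properties hold on $U$, together with $0<b_j<\beta$ and $\frac12\le\kappa\leq2$.

\emph{Step 2: eigenfunctions.} Let $q_j(y,p):=(-1)^{j-1}T_j^2\,Q(\sigma_j(y,a))$, and let $w_j$ solve
\[
h^2w_j''+q_jw_j=0\ \text{ on }[0,1],\qquad w_j(0)=0,\quad w_j'(0)=1 .
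\]
We have $q_1>0$. For $j\geq2$ and $s\in[a_{j-1},a_j]$, the polynomial $(-1)^{j-1}Q(s)$ is $s-(a_j-b_j)$ times a positive function. Thus $q_j$ is $y-\tau_j(p)$ times a smooth positive function, where $\tau_j(p)\in(0,1)$ is defined by $\sigma_j(\tau_j,a)=a_j-b_j$. The integral of $\sqrt{q_j}$ over $\{q_j>0\}$ equals $I_j$. Lemma \ref{lem:BS}(i), applied to each $q_j$, provides $\Theta_h$ with $\|\Theta_h-I\|_{C^1(U)}\leq Ch$, such that $\Theta_h(p)\in\pi h\Z^n$ exactly when $w_j(1)=0$ for all $j$.

Suppose that this is the case, and let $u:=\prod_jw_j(y_j)$ and $\mu:=\kappa/h$. By \eqref{eq:laplacian} and Lagrange's interpolation formula for the leading coefficient of $Q$,
\[
-h^2\Delta u=\sum_j\frac{Q(s_j)}{\prod_{l\neq j}(s_l-s_j)}\,u=\kappa^2u\qquad\text{in }E_a^+ .
\]
The function $u$ is real, continuous on $\overline{E_a^+}$, and zero on $\partial E_a^+$. So for $\eps>0$ the function $u_\eps:=\operatorname{sgn}(u)(|u|-\eps)_+$ is Lipschitz with compact support in $E_a^+$, and
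\[
\int|\nabla u_\eps|^2=\int\nabla u\cdot\nabla u_\eps=\mu^2\int uu_\eps\leq\mu^2\int u^2 .
\]
Letting $\eps\to0$ shows that $u\in H_0^1(E_a^+)$. Its extension to $E_a$ that is odd in each $x_i$ is then a Dirichlet eigenfunction with eigenvalue $\mu^2$.

\emph{Step 3: localisation.} Outside $G$, we have $\sigma_j(y_j,a)<\sigma_j(\tau_j,a)-\beta$ for some $j\geq2$. This forces $y_j<\tau_j-d$, with $d>0$ independent of $p\in U$. By Lemma \ref{lem:BS}(ii) and Fubini's theorem,
\[
\int_{[0,1]^n\setminus G}u^2\,\rd y\leq C\re^{-c/h}\int_{[0,1]^n}u^2\,\rd y\leq2C\re^{-c/h}\int_Gu^2\,\rd y
\]
for small $h$; the second inequality follows from the first. The weight $W$ is bounded above everywhere and bounded below on $G$. The inequality between the outer terms therefore also holds with $\rd x$ in place of $\rd y$ and a larger $C$. By \eqref{eq:G} and $\mu\leq2/h$, this gives \eqref{eq:localised} after we normalise $u$ and decrease $c$ and $h_0$.
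\end{proof}

\subsection{Dependence of the frequencies on the ellipsoid}

The next lemma will imply that different eigenfrequencies move with different velocities as $a$ varies.

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
Let $a^0\in\cA$, and let $p^0=(1,b^0,a^0)$, where the entries of $b^0$ are positive and sufficiently small. Then the map $\Psi(\kappa,b,a):=(I(\kappa,b,a),a)$ has an invertible derivative at $p^0$. If $\kappa=F(\xi,a)$ is the first component of its local inverse, then the $n\times n$ matrix $\partial_\xi\nabla_aF$ is invertible at $\Psi(p^0)$.
\end{lemma}

\begin{proof}
Substituting $s=a_1-\zeta^2$ and $s=a_j-b_j\zeta$, respectively, in \eqref{eq:actions}, we get
\begin{align*}
I_1&=\kappa\int_0^{\sqrt{a_1}}\prod_{i\geq2}\Big(1-\frac{b_i}{a_i-a_1+\zeta^2}\Big)^{1/2}\rd\zeta,\\
I_j&=\frac{\kappa b_j}{2}\int_0^1\Big(\frac{1-\zeta}{\zeta}\Big)^{1/2}(a_j-a_1-b_j\zeta)^{-1/2}\prod_{i\neq1,j}\Big(1-\frac{b_i}{a_i-a_j+b_j\zeta}\Big)^{1/2}\rd\zeta .
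\end{align*}
These formulas extend $I$ smoothly to a full neighbourhood of $(1,0,a^0)$. Both conclusions are open conditions, so it is enough to verify them at that point.

At $b=0$ we have $I=(\kappa\sqrt{a_1},0,\dots,0)$. With $\vartheta_j:=\arcsin\sqrt{a_1/a_j}$, the differentials there, for fixed $a$, are
\[
\rd I_1=\sqrt{a_1}\,\rd\kappa-\sum_{j\geq2}\frac{\kappa\,\vartheta_j}{2\sqrt{a_j-a_1}}\,\rd b_j,\qquad
\rd I_j=\frac{\pi\kappa}{4\sqrt{a_j-a_1}}\,\rd b_j\quad(j\geq2).
\]
Hence $D\Psi$ is invertible. Solving for $\rd\kappa$ gives, for all $(\xi_1,a)$ near $\big((a_1^0)^{1/2},a^0\big)$,
\[
\nabla_\xi F\big((\xi_1,0,\dots,0),a\big)=\frac1{\sqrt{a_1}}\Big(1,\frac2\pi\vartheta_2,\dots,\frac2\pi\vartheta_n\Big).
\]
The first component depends only on $a_1$, and the $j$th only on $a_1$ and $a_j$. The Jacobian with respect to $a$ is thus triangular, and its diagonal entries are nonzero.
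\end{proof}

\subsection{Counting close pairs of frequencies}

\begin{proof}[Proof of Proposition \ref{prop:separated}]
It is enough to treat each $\rho\in\{1,\frac12,\frac13,\dots\}$ separately. By a countable covering of $\cA$, it is also enough to treat almost every $a$ in some neighbourhood of a given $a^0\in\cA$. Fix $p^0=(1,b^0,a^0)$ to which both Lemmas \ref{lem:quant} and \ref{lem:nondeg} apply.

\emph{Step 1: solving the quantisation condition.} Let $S:=D\Psi(p^0)$. Take the ball $U$ in Lemma \ref{lem:quant} so small that $|\kappa-1|\leq\frac1{10}$ and $\|\mathrm{Id}-S^{-1}D\Psi\|\leq\frac14$ on $U$. Let $\Psi_h(p):=(\Theta_h(p),a)$. For small $h$ we have $\|\mathrm{Id}-S^{-1}D\Psi_h\|\leq\frac12$ on $U$.

Hence there are closed cubes $X$ and $Y$, centred at $I(p^0)$ and $a^0$ and independent of $h$, such that $p\mapsto p-S^{-1}(\Psi_h(p)-z)$ is a contraction of $U$ into its interior for all $z\in X\times Y$ and all small $h$. The same is true with $\Psi$ in place of $\Psi_h$. This defines smooth inverses $\Psi_h^{-1},\Psi^{-1}:X\times Y\to U$.

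We have $|\Psi(\Psi_h^{-1}(z))-z|\leq Ch$, and $\Psi$ is bi-Lipschitz on $U$, so the two inverses differ by $O(h)$. So do their derivatives, because $D\Psi$ is Lipschitz and $D\Psi_h-D\Psi=O(h)$. The first component $F_h$ of $\Psi_h^{-1}$ therefore satisfies
\begin{equation}\label{eq:Fh}
\|F_h-F\|_{C^1(X\times Y)}\leq Ch .
\end{equation}
By Lemma \ref{lem:quant}, for $\xi\in X\cap\pi h\Z^n$ and $a\in Y$,
\begin{equation}\label{eq:mu}
\mu_\xi(a):=h^{-1}F_h(\xi,a)\in\big[\tfrac{9}{10}h^{-1},\tfrac{11}{10}h^{-1}\big]\quad\text{is a $(\rho,c)$-frequency of }E_a .
\end{equation}

\emph{Step 2: transversality.} Let $M:=\partial_\xi\nabla_aF(\Psi(p^0))$. By Lemma \ref{lem:nondeg}, there is $\gamma>0$ with $|Mv|\geq3\gamma|v|$ for all $v\in\R^n$. Shrink $X$ and $Y$ so that $\|\partial_\xi\nabla_aF-M\|\leq\gamma$ on $X\times Y$. By \eqref{eq:Fh} and the convexity of $X$,
\[
\big|h\nabla_a(\mu_\xi-\mu_{\xi'})-M(\xi-\xi')\big|\leq\gamma|\xi-\xi'|+C_1h\qquad\text{on }Y,
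\]
with $C_1$ independent of $h$, $\xi$, and $\xi'$. To absorb the last term we pass to a sublattice. Fix a positive integer $L\geq C_1/(\pi\gamma)$ and let $Z_h:=X\cap L\pi h\Z^n$. Then $ch^{-n}\leq\#Z_h\leq Ch^{-n}$ for small $h$.

Let $\xi,\xi'\in Z_h$ be distinct, so that $C_1h\leq\gamma|\xi-\xi'|$. The derivative of $\mu_\xi-\mu_{\xi'}$ along the fixed unit vector $M(\xi-\xi')/|M(\xi-\xi')|$ is then at least $\gamma|\xi-\xi'|/h$ throughout $Y$. Slicing the convex set $Y$ by lines in this direction gives
\begin{equation}\label{eq:pair}
\big|\{a\in Y:|\mu_\xi(a)-\mu_{\xi'}(a)|<\eta\}\big|\leq\frac{C\eta h}{|\xi-\xi'|}\qquad\text{for all }\eta>0 .
\end{equation}

\emph{Step 3: averaging over $a$.} Let $N_h(a,\eta)$ be the number of ordered pairs of distinct $\xi,\xi'\in Z_h$ with $|\mu_\xi(a)-\mu_{\xi'}(a)|<\eta$. Summing \eqref{eq:pair} and using $n\geq2$, we obtain
\[
\int_Yh^nN_h(a,\eta)\,\rd a\leq C\eta\sum_{\nu\in\Z^n,\ 0<|\nu|\leq C/h}\frac1{|\nu|}\leq C\eta\,h^{1-n}.
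\]
Take $h=h_l:=2^{-l/2}$ with $l$ a large integer. Monotone convergence and Fatou's lemma show, respectively, that for almost every $a\in Y$
\begin{equation}\label{eq:ae}
\sum_lh_l^n\,N_{h_l}\big(a,l^{-2}h_l^{n-1}\big)<\infty\qquad\text{and}\qquad\liminf_{l\to\infty}\ h_l^n\,N_{h_l}\big(a,h_l^{n-1}\big)<\infty .
\end{equation}

\emph{Step 4: selecting separated frequencies.} Fix such an $a$. Join distinct points $\xi,\xi'\in Z_{h_l}$ by an edge if $|\mu_\xi(a)-\mu_{\xi'}(a)|<l^{-2}h_l^{n-1}$. By the first part of \eqref{eq:ae}, the average degree of this graph is at most some $d$ independent of $l$. At least half of the vertices have degree at most $2d$. Choosing among them greedily, we find at least $\#Z_{h_l}/(4d+2)$ vertices with no edges between them.

For each large $K$ there is an $l$ with $1.2K\leq h_l^{-1}\leq1.7K$, and then $l\leq C\log K$. By \eqref{eq:mu}, the selected frequencies lie in $[K,2K]$, and the first assertion follows. For the second assertion, repeat the argument with the threshold $h_l^{n-1}$, along a subsequence given by the second part of \eqref{eq:ae}, and take $K=h_l^{-1}/1.2$.
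\end{proof}

\subsection{From separated frequencies to the resolvent}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $a$ be as in Proposition \ref{prop:separated}.

\emph{Proof of Part (i).} Let $V$ be as in the definition of an $E_a$-cavity. Choose $\varphi\in C_c^\infty(V;[0,1])$ equal to one near $L_a$, with $\chi=1$ on $\supp\varphi$. Then choose $\rho>0$ so that $\varphi=1$ near $\overline{E_a}\cap\{|x'|\leq2\rho\}$, and let $c$ be given by Proposition \ref{prop:separated}.

Let $\mu\in[K,2K]$ and $u$ satisfy \eqref{eq:localised}. The function $v:=\varphi u$, extended by zero, lies in the domain of $P$, and $(P-\mu^2)v=-[\Delta,\varphi]u$. Test the equation for $u$ against $\omega^2\bar u$, where $\omega$ is smooth, vanishes for $|x'|\leq\rho$, and equals one for $|x'|\geq2\rho$. This gives $\|\nabla u\|_{L^2(E_a\cap\{|x'|>2\rho\})}\leq C\mu\re^{-c\mu}$. For large $K$ we therefore have $\|v\|\geq\frac12$ and
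\[
\|(P-\mu^2)v\|\leq\tfrac12\re^{-cK/2}\|v\| .
\]
The identity $v=\chi R(k)\chi\,(P-k^2)v$ holds for $\Imag k>0$, and hence for $k>0$. If $t\leq\re^{cK/2}$, $k\in[K,2K]$, and $|k-\mu|<(8Kt)^{-1}$, then $\|(P-k^2)v\|<\|v\|/t$. Consequently $\|\chi R(k)\chi\|>t$.

Apply this to the frequencies provided by Proposition \ref{prop:separated}, and let $\eta$ be the lower bound on their mutual distances. The open intervals of radius $\min\{(8Kt)^{-1},\eta/2\}$ about them are disjoint, and at least half of each lies in $[K,2K]$. Thus
\[
m_\chi(K,t)\geq cK^n\min\big\{(8Kt)^{-1},\,\eta/2\big\}.
\]
Inserting the two values of $\eta$ and decreasing $c$ proves both assertions.

\emph{Proof of Part (ii).} Since $C\Phi$ also fails \eqref{eq:test}, we may take $C=1$. For large $j$ let $t_j:=\Phi(2^{j+1})$. By monotonicity,
\[
\int_{2^{j+1}}^{2^{j+2}}\frac{k^{n-2}}{\Phi(k)}\,\rd k\leq4^{n-1}\,\frac{2^{j(n-1)}}{t_j},\qquad\text{and hence}\qquad\sum_j\frac{2^{j(n-1)}}{t_j}=\infty .
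\]
The terms with $t_j>\exp(c2^j)$ have a finite sum, so the sum over the remaining $j$ still diverges. For those $j$, by \eqref{eq:lower},
\[
\big|\{k\in[2^j,2^{j+1}]:\|\chi R(k)\chi\|>\Phi(k)\}\big|\geq m_\chi(2^j,t_j)\geq c\min\big\{2^{j(n-1)}/t_j,\,1\big\}.
\]
The sum of the right-hand sides is infinite.
\end{proof}

\begin{remark}[Optimality of Theorem \ref{thm:bb} for every $n^\#$]
Let $P$ be the direct sum of $-\Delta$ on $L^2(\R^n)$ and the diagonal operator with entries $j^{2/n^\#}$ on $\ell^2(\mathbb N)$, the second space being part of the black box. Then \eqref{eq:growth} holds. For large $K$, the interval $[K,2K]$ contains at least $cK^{n^\#}$ of the numbers $j^{1/n^\#}$, at mutual distances at least $cK^{1-n^\#}$. Hence $m_\chi(K,t)\geq c\min\{K^{n^\#-1}/t,K\}$ when $\chi=1$ near $\overline{B_{R_0}}$. The argument just given shows that the integral condition in Theorem \ref{thm:bb}(ii) is necessary.
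\end{remark}

\appendix

\section{A Bohr--Sommerfeld rule that can be differentiated in the parameters}

The quantisation rule below is classical. We give a proof because we need the remainder to be small in $C^1$ with respect to the parameters.

\begin{lemma}\label{lem:BS}
Let $U\subset\R^N$ be a closed ball and let $q\in C^\infty([0,1]\times U;\R)$. Suppose that either

(a) $q>0$, in which case put $\tau:=0$; or

(b) $q(y,p)=(y-\tau(p))\,r(y,p)$, where $\tau:U\to(0,1)$ and $r>0$ are smooth.

\noindent
Let $I(p):=\int_\tau^1\sqrt q\,\rd y$, and let $w$ solve $h^2w''+qw=0$ with $w(0)=0$ and $w'(0)=1$. The following hold for all small $h>0$, with constants independent of $h$ and $p$.

(i) There is a smooth $\Theta_h:U\to\R$ with $\|\Theta_h-I\|_{C^1(U)}\leq Ch$, such that $w(1)=0$ if and only if $\Theta_h(p)\in\pi h\Z$.

(ii) In case (b), for every $d>0$ there are $c,C>0$ such that $\int_0^{\tau-d}w^2\leq C\re^{-c/h}\int_0^1w^2$ whenever $\tau>d$.
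\end{lemma}

\begin{proof}
In case (b), $q\leq0$ on $[0,\tau]$. On that interval $w$ is therefore increasing and convex, and $w(y)\geq y$. In particular $\|w\|^2:=\int_0^1w^2\geq c$.

\emph{Proof of Part (i).} Let $e:=h^2(w')^2+qw^2$. For any smooth $g$, the equation gives
\begin{equation}\label{eq:virial}
\Big(ge-h^2g'ww'+\tfrac12h^2g''w^2\Big)'=\Big(2qg'+q'g+\tfrac12h^2g'''\Big)w^2 .
\end{equation}
Given $f\in C^\infty([0,1]\times U)$, we solve $2qg'+q'g=f$ by
\[
g(y):=\frac{\operatorname{sgn}(y-\tau)}{2\sqrt{|q(y)|}}\int_\tau^y\frac{f}{\sqrt{|q|}} .
\]
This function is smooth on $[0,1]\times U$. That is clear in case (a), and in case (b) it follows from
\[
g(y)=\frac1{2\sqrt{r(y)}}\int_0^1\frac{f(\tau+\zeta(y-\tau))}{\sqrt{\zeta\,r(\tau+\zeta(y-\tau))}}\,\rd\zeta .
\]
Integrate \eqref{eq:virial} over $[0,1]$. Since $q(1)\geq c$, the boundary term at $y=1$ is $(g(1)+O(h))\,e(1)$. The boundary term at $y=0$ is $h^2g(0)$, which vanishes in case (a) and is $O(h^2)\|w\|^2$ in case (b). Thus
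\[
\int_0^1fw^2=\big(g(1)+O(h)\big)e(1)+O(h^2)\|w\|^2 .
\]
The choice $f=1$ shows that $\|w\|^2\leq Ce(1)$ for small $h$. For each fixed $f$ we conclude that
\begin{equation}\label{eq:average}
\frac{\sqrt{q(1)}}{e(1)}\int_0^1fw^2=\int_\tau^1\frac{f}{2\sqrt q}+O(h).
\end{equation}

The complex number $hw'(1)+\ri\sqrt{q(1)}\,w(1)$ has squared modulus $e(1)>0$. Since $U$ is a ball, it has a smooth argument $\theta(p)$, and $w(1)=0$ exactly when $\theta\in\pi\Z$. Let a dot denote the derivative with respect to one component of $p$. Differentiating the equation gives $h^2(w'\dot w-w\dot w')'=\dot q\,w^2$, and $w'\dot w-w\dot w'$ vanishes at $y=0$. Therefore
\[
h\dot\theta=\frac{h^2\sqrt q\,(w'\dot w-w\dot w')+h^2ww'\,\dot q/(2\sqrt q)}{e}\bigg|_{y=1}
=\frac{\sqrt{q(1)}}{e(1)}\int_0^1\dot q\,w^2+O(h).
\]
By \eqref{eq:average} with $f=\dot q$, this equals $\dot I+O(h)$. Choose an integer $\nu=\nu(h)$ such that $\Theta_h:=h(\theta+\pi\nu)$ is within $\pi h$ of $I$ at the centre of $U$. Since $\nabla_p(\Theta_h-I)=O(h)$ on $U$, Part (i) follows.

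\emph{Proof of Part (ii).} On $[\tau-d,\tau-d/2]$ we have $h^2w''\geq c_1^2w$ for some $c_1>0$, and $w,w'\geq0$. By comparison, $w(\tau-d/2)\geq w(\tau-d)\cosh(c_1d/(2h))$. Since $w$ is increasing on $[0,\tau]$,
\[
\int_0^{\tau-d}w^2\leq w(\tau-d)^2\leq4\re^{-c_1d/h}\,w(\tau-d/2)^2\leq\frac8d\,\re^{-c_1d/h}\int_{\tau-d/2}^\tau w^2 .\qedhere
\]
\end{proof}

\section{Weyl-type bounds on the localised spectral projector}\label{app:weyl}

\begin{proof}[Proof of Lemma \ref{lem:weyl}]
\emph{Proof of Part (i).} The Dirichlet heat kernel of an open set is nonnegative and bounded by the free heat kernel \cite[Example 2.1.8]{Davies}. Hence, for $s>0$,
\[
\|\chi\Pi_\Lambda\|_\HS^2\leq\re^{2s\Lambda}\|\chi\re^{-sP}\|_\HS^2
\leq\re^{2s\Lambda}\iint\chi(x)^2\,\frac{\re^{-|x-y|^2/(2s)}}{(4\pi s)^{n}}\,\rd y\,\rd x
=\frac{\re^{2s\Lambda}}{(8\pi s)^{n/2}}\|\chi\|_{L^2}^2 .
\]
Take $s=1/(2\Lambda)$.

\emph{Proof of Part (ii).} Fix an integer $N>n^\#/4$, and let $u$ lie in the range of $\Pi_\Lambda$. Then $\|P^ju\|\leq\Lambda^j\|u\|$ for all $j$, and $P^ju=(-\Delta)^ju$ in $\{|x|>R_0\}$. By interior elliptic regularity, $u$ is smooth there, and
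\begin{equation}\label{eq:elliptic}
\|u\|_{H^{2N}(\Omega)}\leq C_\Omega\Lambda^N\|u\|\qquad\text{for every open }\Omega\Subset\{|x|>R_0\}.
\end{equation}
With $\psi$ as in \S\ref{sec:abstract}, write $\chi=\chi'+\chi''$, where $\chi':=\chi\psi$ and $\chi'':=\chi(1-\psi)$. The function $\chi'$ is supported in $B_{R_1}$ and is constant near $\overline{B_{R_0}}$. By induction on $N$, it follows that $\chi'u$ lies in the domain of $(P^\#)^N$, with
\[
(P^\#)^N\chi'u=\chi'P^Nu+[(-\Delta)^N,\chi']u .
\]
By \eqref{eq:elliptic}, the operator $(I+|P^\#/\Lambda|^N)\chi'\Pi_\Lambda$ is therefore bounded uniformly in $\Lambda\geq1$. Using \eqref{eq:growth} on dyadic ranges of eigenvalues, we obtain
\[
\|\chi'\Pi_\Lambda\|_\HS^2\leq C\sum_j\big(1+|\lambda_j/\Lambda|^N\big)^{-2}\leq C\sum_{i\geq0}2^{-2Ni}(2^i\Lambda)^{n^\#/2}\leq C\Lambda^{n^\#/2}.
\]
The function $\chi''$ has compact support in $\{|x|>R_0\}$. By \eqref{eq:elliptic}, the same argument applies to it, with $P^\#$ replaced by the Laplacian on a flat torus large enough to contain $\supp\chi$. This gives $\|\chi''\Pi_\Lambda\|_\HS^2\leq C\Lambda^{n/2}$, and $n\leq n^\#$.
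\end{proof}

\begin{thebibliography}{99}

\bibitem{AENSS}
M.~Aizenman, A.~Elgart, S.~Naboko, J.~H.~Schenker, and G.~Stolz, \emph{Moment analysis for localization in random Schr\"odinger operators}, Invent. Math., 163 (2006), pp.~343--413.

\bibitem{BCGLL}
T.~Betcke, S.~N.~Chandler-Wilde, I.~G.~Graham, S.~Langdon, and M.~Lindner, \emph{Condition number estimates for combined potential boundary integral operators in acoustics and their boundary element discretisation}, Numer. Methods Partial Differential Equations, 27 (2011), pp.~31--69.

\bibitem{Burq}
N.~Burq, \emph{D\'ecroissance de l'\'energie locale de l'\'equation des ondes pour le probl\`eme ext\'erieur et absence de r\'esonance au voisinage du r\'eel}, Acta Math., 180 (1998), pp.~1--29.

\bibitem{Cap}
Y.~Capdeboscq, \emph{On the scattered field generated by a ball inhomogeneity of constant index}, Asymptot. Anal., 77 (2012), pp.~197--246.

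\bibitem{CLP}
Y.~Capdeboscq, G.~Leadbetter, and A.~Parker, \emph{On the scattered field generated by a ball inhomogeneity of constant index in dimension three}, Contemp. Math., 577 (2012), pp.~61--80.

\bibitem{CS25}
S.~N.~Chandler-Wilde and S.~Sadeghi, \emph{The cut-off resolvent can grow arbitrarily fast in obstacle scattering}, arXiv:2508.16958 (2025).

\bibitem{CS26}
S.~N.~Chandler-Wilde and S.~Sadeghi, \emph{Integral equation methods for scattering by general compact obstacles: wavenumber-explicit estimates}, arXiv:2601.19456 (2026).

\bibitem{Davies}
E.~B.~Davies, \emph{Heat Kernels and Spectral Theory}, Cambridge University Press, 1989.

\bibitem{DZ}
S.~Dyatlov and M.~Zworski, \emph{Mathematical Theory of Scattering Resonances}, American Mathematical Society, 2019.

\bibitem{GH}
S.~Gomes and A.~Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc., 24 (2022), pp.~1769--1790.

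\bibitem{HZ}
H.~Hezari and S.~Zelditch, \emph{Eigenfunction asymptotics and spectral rigidity of the ellipse}, arXiv:2006.16685 (2020).

\bibitem{HJ}
L.~Hillairet and C.~M.~Judge, \emph{Generic simplicity of ellipses}, arXiv:2403.07377 (2024).

\bibitem{LSW}
D.~Lafontaine, E.~A.~Spence, and J.~Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math., 74 (2021), pp.~2025--2063. Numbering refers to arXiv:1903.12172.

\bibitem{Naboko}
S.~N.~Naboko, \emph{Structure of the singularities of operator functions with a positive imaginary part}, Funct. Anal. Appl., 25 (1991), pp.~243--253.

\bibitem{Sarnak}
P.~Sarnak, \emph{Values at integers of binary quadratic forms}, in Harmonic Analysis and Number Theory, CMS Conf. Proc. 21, American Mathematical Society, 1997, pp.~181--203.

\bibitem{SZ}
J.~Sj\"ostrand and M.~Zworski, \emph{Complex scaling and the distribution of scattering poles}, J. Amer. Math. Soc., 4 (1991), pp.~729--769.

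\bibitem{TZ}
S.-H.~Tang and M.~Zworski, \emph{Resonance expansions of scattered waves}, Comm. Pure Appl. Math., 53 (2000), pp.~1305--1334.

\bibitem{Yafaev}
D.~R.~Yafaev, \emph{Mathematical Scattering Theory: General Theory}, American Mathematical Society, 1992.

\end{thebibliography}

\end{document}
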